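\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Structural stability through singularities]{Structural stability of mean curvature flow, anisotropic flows through singularities, and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that mean curvature flow through cylindrical singularities is structurally stable in every dimension. Suppose that the mean curvature flow of a closed hypersurface has only cylindrical singularities. Then its evolution by any speed sufficiently close to the mean curvature, in a scale invariant sense, is unique for all time. This evolution has canonical neighborhoods at all small scales and a mean convex neighborhood around every singular point, and it depends in a Lipschitz manner on the initial data and on the equation. The speed may be anisotropic and fully nonlinear, and it need not admit a variational structure or a monotonicity formula. As an application, the anisotropic mean curvature flow of an embedded two-sphere, or of a generic surface of any genus, is well-posed through all singularities if the anisotropy is sufficiently small in terms of the initial surface.
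\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M_t=\partial K_t\subset\R^{n+1}$, $n\geq 2$, be closed hypersurfaces with outward unit normal $\nu$ and second fundamental form $A=D\nu$. They move with speed $F$ if
\begin{equation}\label{eq_flow}
(\partial_t x)^\perp=-F(A,\nu)\,\nu .
\end{equation}
The choice $F=H=\tr A$ is mean curvature flow. An interface with a direction dependent surface energy $\gamma$ and mobility $m$ moves instead by \emph{anisotropic mean curvature flow},
\begin{equation}\label{eq_aniso}
F(A,\nu)=m(\nu)\tr\big(D^2\gamma(\nu)A\big),
\end{equation}
where $\gamma$ is extended to be homogeneous of degree one. These flows become singular in finite time. One can always continue them as level set flows \cite{CGG,ES}, but a level set flow may develop an interior, and then the evolution is not unique.

For mean curvature flow this problem is by now well understood. White developed the theory of mean convex flows \cite{White_size,White_nature,White_subsequent}, see also \cite{HK}. Choi, Haslhofer and Hershkovits \cite{CHH} proved that every spherical or cylindrical singularity of a surface has a mean convex neighborhood. Together with a theorem of Hershkovits--White \cite{HW}, this gives uniqueness through such singularities. The result was extended to necks in higher dimensions in \cite{CHHW}, and to all cylinders by Bamler--Lai \cite{BL}. Combining it with \cite{Brendle,CCMS,CCS} and their proof of the multiplicity one conjecture, Bamler--Kleiner \cite{BK} showed that the flow of embedded two-spheres, and of generic surfaces, is well-posed.

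All of this rests on Huisken's monotonicity formula \cite{Huisken}, which is special to the area functional, cf.\ \cite{Allard_area}. For other speeds much less is known. There are results for convex data \cite{Andrews}, and for mean convex data in the setting of weak solutions \cite{CN}. For certain concave isotropic speeds there are convexity estimates \cite{Lynch} and a flow with surgery for two-convex data \cite{BH}. For recent work on weak solutions of \eqref{eq_aniso} and on anisotropic varifolds, see \cite{ADMS,DP,DFT}. We know of no earlier result which describes the singularities of \eqref{eq_aniso}, or proves uniqueness past them, for initial data as general as those considered below. It is thus natural to ask whether the theory of flows through singularities is an accident of one exact equation, or whether it survives when the equation is changed.

Continuous dependence does not answer this question. A singularity involves infinitely many scales, and a perturbation such as \eqref{eq_aniso} has the same size at each of them. In particular, the error in the monotonicity formula is not summable over the scales. In this paper we show that the theory survives nevertheless.

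\subsection{Structural stability}

We regard $A$ as a symmetric matrix with $A\nu=0$. A function of $(A,\nu)$ is extended to all symmetric matrices by replacing $A$ with $PAP$, where $P=I-\nu\otimes\nu$.

\begin{definition}[admissible speeds]\label{def_adm}
A speed $F=\tr A+E(A,\nu)$ is \emph{$\delta$-admissible} if $E$ is continuous, is smooth where $A\neq0$, and satisfies there
\begin{equation}
|D_A^kD_\nu^l E|\leq\delta\,|A|^{1-k}\qquad(k+l\leq3).
\end{equation}
\end{definition}

This class is invariant under parabolic rescaling. It contains \eqref{eq_aniso} if $\gamma$ and $m$ are smooth and $\|\gamma-1\|_{C^5(S^n)}+\|m-1\|_{C^3(S^n)}$ is small. It also contains fully nonlinear speeds such as $H\pm\eps|A|$ for small $\eps$. No symmetry, concavity or variational structure is required.

Let $M$ be a smooth closed embedded hypersurface, and let $d_M$ be its signed distance function, negative inside. Let $u$ be the viscosity solution of the level set equation for \eqref{eq_flow} whose initial value is a truncation of $d_M$. We write
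\begin{equation}
\cM(M,F)=\{u=0\}\subset\R^{n+1}\times[0,\infty),\qquad K_t=\{u(\cdot,t)\leq0\}.
\end{equation}
A point of $\cM(M,F)$ is \emph{regular} if in a space-time neighborhood this set is a classical $C^2$ solution of \eqref{eq_flow}. Otherwise it is \emph{singular}.

By a \emph{cylinder} we mean a round shrinking $S^k\times\R^{n-k}$ with $1\leq k\leq n$, so spheres are included. We say that the mean curvature flow of $M$ \emph{has only cylindrical singularities} if $\cM(M,H)$ is the support of a unit-regular integral Brakke flow starting at $M$, all of whose tangent flows are hyperplanes or cylinders of multiplicity one. A \emph{model} is a static hyperplane, or one of the convex ancient mean curvature flows with cylindrical blowdown classified in \cite{BL}. For $n=2$ the models are the plane, the sphere, the cylinder, the bowl soliton and the ancient oval \cite{CHH}.

A flow is \emph{$\eta$-close to a model $\cZ$ at $X$ at scale $r$} if the following holds after moving $X$ to the origin and rescaling parabolically by $1/r$. Within $\{|x|\leq\eta^{-1},|t|\leq\eta^{-2}\}$, each of the two flows lies in the $\eta$-neighborhood of the other. Moreover, near the points of this region where $\cZ$ has regularity scale at least $\eta$, the flow is a normal graph over $\cZ$ with $C^2$-norm at most $\eta$.

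\begin{theorem}[structural stability]\label{thm_main}
Suppose that the mean curvature flow of $M\subset\R^{n+1}$ has only cylindrical singularities, and let $\eta>0$. Then there are constants $\delta,r_0,t_0>0$ and $C<\infty$, and a $C^\infty$-neighborhood $\cU$ of $M$, such that for every $M'\in\cU$ and every $\delta$-admissible speed $F$ the flow $\cM'=\cM(M',F)$ has the following properties.
\begin{enumerate}
\item[(i)] \emph{Uniqueness.} We have $\cM'=\partial\{u<0\}=\partial\{u>0\}$. Thus the level set flow does not fatten, and it coincides with the inner and the outer flow.
\item[(ii)] \emph{Canonical neighborhoods.} All points with $t<t_0$ are regular. At each of its points with $t\geq t_0$, and at each scale $r\leq r_0$, the flow $\cM'$ is $\eta$-close to a model.
\item[(iii)] \emph{Mean convex neighborhoods.} Every singular point has a neighborhood $B\times I$ in which the flow moves strictly in one direction. That is, either $K_{t_2}\cap B\subset\operatorname{Int}K_{t_1}$ for all $t_1<t_2$ in $I$, or $K_{t_1}\cap B\subset\operatorname{Int}K_{t_2}$ for all $t_1<t_2$ in $I$.
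\item[(iv)] \emph{Partial regularity.} The singular set has parabolic Hausdorff dimension at most $n-1+\eta$.
\item[(v)] \emph{Lipschitz dependence.} If $M''\in\cU$, and $F'$ is $\delta$-admissible with $|F-F'|\leq\vartheta|A|$, then the Euclidean Hausdorff distance between $\cM'$ and $\cM(M'',F')$ is at most $C(\vartheta+\sup|d_{M'}-d_{M''}|)$.
\end{enumerate}
\end{theorem}

Stability of singularities under perturbations of the initial data has been studied, for example, in \cite{SchulzeSesum}. The point of Theorem \ref{thm_main} is that the equation is perturbed, at all scales simultaneously. An elliptic precedent is the regularity theory for minimizers of integrands close to the area \cite{ASS}.

\subsection{Anisotropic flows through singularities}

Theorem \ref{thm_main} carries the well-posedness theorems of \cite{CHH,BK} over to an open set of equations. Compactness below refers to the smooth topology.

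\begin{theorem}[two-spheres and generic surfaces]\label{thm_spheres}
There is an open and dense set $\mathcal G$ of closed embedded surfaces in $\R^3$, which contains all embedded two-spheres, with the following property. For every compact family $\mathcal C\subset\mathcal G$ and every $\eta>0$ there is a $\delta>0$ such that every flow with $\delta$-admissible speed starting in $\mathcal C$ is unique through all singularities. It is regular at almost every time, and each singular point has a mean convex neighborhood. At all small scales it is $\eta$-close to a plane, a sphere, a cylinder, a bowl soliton or an ancient oval.

In particular, this applies to the anisotropic mean curvature flow \eqref{eq_aniso} whenever $\gamma$ and $m$ are sufficiently close to $1$.
\end{theorem}

In higher dimensions we obtain a counterpart of White's structure theory.

\begin{corollary}[mean convex hypersurfaces]\label{cor_meanconvex}
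The conclusions of Theorem \ref{thm_main} hold for every smooth closed embedded hypersurface $M\subset\R^{n+1}$ with $H>0$.
\end{corollary}

Let us state the limits of these results. They are perturbative. The constant $\delta$ comes from a compactness argument and depends on the initial hypersurface, and we do not obtain one $\delta$ that serves all two-spheres. Nothing is claimed for large anisotropies, or for flows with noncylindrical singularities. For a fixed speed, we show that the blowups are close to models, not that they are exactly convex or selfsimilar. The classification of ancient flows from \cite{BL} is used as an input.

\subsection{Outline of the proofs}

In Section \ref{sec_limits}, we study smooth flows that are \emph{controlled} in the following sense. Their regularity scale is bounded below in terms of the mean curvature, and their Gaussian areas are at most $1.9$. We prove that as $\delta\to0$ such flows converge to unit-regular Brakke flows, and that every ancient limit is a model. Models are controlled with strictly better constants. Thus, whatever is lost through the perturbation is recovered after boundedly many scales. This restoring effect takes the place of the monotonicity formula. The scheme of assuming an estimate and improving it by a blowup argument follows Perelman \cite{Perelman} and Haslhofer--Kleiner \cite{HK}.

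Such an argument needs a first time at which the estimate fails. A weak solution does not provide one, since the failure could begin at infinitesimal scale. Moreover, for a general speed there is no varifold solution to work with. In Section \ref{sec_graphs}, we therefore approximate the level set flow by steep graphs in $\R^{n+2}$, as in Evans--Spruck \cite{ES}, and prove that these smooth flows are controlled uniformly in the slope. The graphs have to level off at the top and at the bottom. We give them exponential tails, for which there is an a priori slope estimate, cf.\ \cite{SaezSchnurer}.

In Section \ref{sec_spacing}, we compare two Jacobi fields on the graphs, namely the speed and the vertical component of the normal. The comparison bounds the space-time gradient of the level set function from below. Using time translation as a barrier near mean convex singularities is the idea behind \cite{HW}. Related barriers for the Jacobi equation of mean curvature flow, up to the first singular time, appear in \cite{CM_levelset}.

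In Section \ref{sec_conclusion}, we pass to the limit and prove the results stated above.

\section{Preliminaries}\label{sec_prelim}

Here and in Section \ref{sec_limits} we consider hypersurfaces of dimension $d\geq2$ in $\R^{d+1}$. Later we take $d=n+1$.

\subsection{Brakke flows and controlled flows}

We write $X=(x,t)$ and $P(X,r)=B(x,r)\times(t-r^2,t]$. For a family of measures $\mu_t$, set
\begin{equation}
G_{y,r}(\mu)=\int(4\pi r^2)^{-d/2}e^{-\frac{|x-y|^2}{4r^2}}\,d\mu(x),\qquad\Theta(X,r)=G_{x,r}(\mu_{t-r^2}).
\end{equation}
The entropy is the supremum of these Gaussian areas. For a Brakke flow, $\Theta(X,r)$ is nondecreasing in $r$, and the density $\Theta(X)=\lim_{r\to0}\Theta(X,r)$ is upper semicontinuous. The \emph{track} of the flow is the set $\{\Theta>0\}$. If the flow is defined for $t<b$, then densities still make sense at time $b$, and we include these points in the track. A flow is \emph{unit-regular} if it is smooth near every point of density one. Such points are called regular.

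We use the compactness theorem for unit-regular integral Brakke flows and the local regularity theorem \cite{Brakke,Ilmanen,White_regularity,SchulzeWhite}. The entropy of an ancient flow with bounded area ratios equals $\lim_{r\to\infty}\Theta(X,r)$ for any $X$. Applying Allard's theorem \cite{Allard} to a blowdown gives the familiar gap: there is an $\eps_0>0$ such that
\begin{equation}\label{eq_gap}
\text{an ancient integral Brakke flow of entropy $\leq1+\eps_0$ has entropy $\leq1$.}
\end{equation}

The \emph{regularity scale} $R(X)$ is the supremum of all $r$ such that every point of the track in $P(X,r)$ is regular and has $|A|\leq1/r$. If the flow has an initial time, then $P(X,r)$ is cut off at that time. The same notation applies to smooth flows with any speed, for which all points are regular.

\begin{definition}[controlled flows]
A flow is \emph{$(\alpha,\Lambda,\rho)$-controlled} if
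\begin{align}
R(X)&\geq\min\{\rho,\alpha/|H(X)|\}&&\text{at every regular point $X$,}\label{C1}\\
G_{y,r}(\mu_t)&\leq\Lambda&&\text{for all $y$, all $t$ and all $r\leq\rho$.}\label{C2}
\end{align}
\end{definition}

For a Brakke flow, it suffices to verify \eqref{C1} before the final time, by continuity and the strong maximum principle.

\subsection{Models}

We need the following results of Bamler--Lai \cite[Thms.\ 1.2, 1.3, 1.10, 1.15]{BL}. They generalize \cite{CHH,CHHW}. By \cite{CM_uniqueness}, a cylindrical blowdown is independent of the sequence of scales.

\begin{theorem}[Bamler--Lai]\label{thm_BL}
\leavevmode
\begin{enumerate}
\item[(a)] An ancient unit-regular integral Brakke flow whose blowdown is a multiplicity one cylinder is convex and noncollapsed. It is the restriction of a flow which is either smooth and eternal, or smooth until it becomes extinct. These maximal flows, together with the static hyperplanes, are the models.
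\item[(b)] Every sequence of models subconverges to a model or to the empty flow.
\item[(c)] For every $\eta>0$ there is an $\eta'>0$ with the following property. Suppose that a time slice $\mu_{s}$ of a unit-regular integral Brakke flow, rescaled by $1/r$ around $y$, is smoothly $\eta'$-close in $B(0,1/\eta')$ to the time $-1$ slice of a cylinder. Then every regular point $X\in B(y,r/\eta)\times[s,s+r^2/\eta]$ has $H(X)\neq0$. Moreover, the flow rescaled by $|H(X)|$ around $X$ is smoothly $\eta$-close to a nonflat model in $B(0,1/\eta)\times[-1/\eta,0]$.
\end{enumerate}
\end{theorem}

A nonflat model has $H>0$. If it becomes extinct, then its singular set is a convex set in the final time slice. By convexity, this set lies in the axis of the tangent cylinder at any of its points. Hence it lies in an affine subspace of dimension at most $d-1$.

\begin{lemma}[control of models]\label{lemma_alpha}
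There is an $\alpha=\alpha(d)\in(0,1)$ such that every model is $(4\alpha,1.6,\infty)$-controlled.
\end{lemma}

\begin{proof}
The entropy of a model is that of its blowdown, and so it is at most $\sqrt{2\pi/e}<1.6$. Suppose that there are models with $R(0)=1$ and $H(0)\to0$. A limit is a model with $H=0$ at a regular point, and thus is a hyperplane. By the local regularity theorem $R(0)\to\infty$, a contradiction.
\end{proof}

We fix this $\alpha$ for the rest of the paper.

\subsection{Admissible speeds}

We always assume that $\delta$ is below a dimensional constant. The level set equation for \eqref{eq_flow} is
\begin{equation}\label{eq_levelset}
u_t=|Du|\,F\Big(\frac{PD^2uP}{|Du|},\nu\Big),\qquad\nu=\frac{Du}{|Du|}.
\end{equation}
It is geometric and degenerate parabolic, and its right hand side is bounded by $C|D^2u|$. Hence it has a unique bounded uniformly continuous viscosity solution for each bounded uniformly continuous initial value, and the comparison principle holds. The sets $\{u<0\}$ and $\{u\leq0\}$ depend only on their initial slices. At points where the gradient of a test function vanishes, it is enough to consider test functions whose Hessian vanishes too. For these facts see \cite{CGG,GGIS} and \cite[Chs.\ 2--4]{Giga}.

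In the remainder of this section, the speed is smooth and $\delta$-admissible. No constant depends on more than its admissibility.

\begin{lemma}[interior estimates]\label{lemma_interior}
Suppose that a smooth flow satisfies $|A|\leq1$ in $P(X,1)$. Then each sheet satisfies uniform parabolic $C^{2,1/2}$-estimates in $P(X,1/2)$. If in addition $|A(X)|\geq\kappa>0$, then $|\nabla A(X)|\leq C(\kappa)$.
\end{lemma}

\begin{proof}
Curvature and speed are bounded. Hence, on parabolic balls of definite size, each sheet is the graph of a function $f$ with small gradient and bounded Hessian. The derivatives $f_k$ solve a linear equation with bounded drift whose leading coefficients are close in $L^\infty$ to those of the heat equation. The $W^{2,1}_p$-estimate for the heat equation persists under such perturbations, for a fixed large $p$. This gives the first assertion. If $|A(X)|\geq\kappa$, then $|A|\geq\kappa/2$ in a neighborhood of definite size. There the speed has bounded derivatives up to order three, and Schauder estimates apply \cite{Lieberman}.
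\end{proof}

Under a normal variation with inward speed $v$, the normal changes by $\nabla v$ and the Weingarten map by $\nabla^2v+vA^2$. Thus the linearization of \eqref{eq_flow} is the \emph{Jacobi operator}
\begin{equation}\label{eq_jacobi}
\cJ v=\cD v-qv,\qquad\cD v=\partial_tv-a^{ij}\nabla_i\nabla_jv-\langle b,\nabla v\rangle .
\end{equation}
Here $\partial_t$ is taken along normal trajectories, $a=D_AF$, $q=\tr(aA^2)$, and
\begin{equation}
|a-I|\leq C\delta,\qquad|b|\leq C\delta|A|,\qquad\tfrac12|A|^2\leq q\leq2|A|^2 .
\end{equation}
Translation invariance in time and space gives $\cJ F=0$ and $\cJ\langle\nu,e\rangle=0$ for every constant vector $e$. For a coordinate function $z$ we have $\partial_tz=-F\nu_z$ and $\nabla^2z=-\nu_zA$. Hence
\begin{equation}\label{eq_Dz}
|\cD z|=\big|(\tr(aA)-F)\nu_z-\langle b,\nabla z\rangle\big|\leq C\delta|A| .
\end{equation}

\section{Limits of controlled flows}\label{sec_limits}

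Throughout this section, $\cN_j$ are smooth flows of properly embedded hypersurfaces in $\R^{d+1}$, defined on intervals $[a_j,b_j]$. Their speeds $F_j$ are smooth and $\delta_j$-admissible. We assume that
\begin{equation}\label{eq_setting}
\delta_j\to0,\qquad\text{$\cN_j$ is $(\alpha,1.9,\rho_j)$-controlled},\qquad\rho_j\to\rho\in(0,\infty],
\end{equation}
and that $a_j\to a$ and $b_j\to b$, where $-\infty\leq a<b\leq\infty$.

\subsection{Compactness and local regularity}

\begin{proposition}[compactness]\label{prop_compact}
After passing to a subsequence, $\cN_j$ converges to a unit-regular integral Brakke flow $\cN$ on $(a,b)$, and the following hold.
\begin{enumerate}
\item[(a)] Let $X_j\to X$ and $r_j\to r>0$, with $t_j-r_j^2\in[a_j,b_j]$. Then
\[
\limsup_j\Theta_j(X_j,r_j)\leq\Theta(X,r')\quad\text{whenever $r'>r$ and $t-r'^2>a$.}
\]
\item[(b)] If $X_j\in\cN_j$ converge to $X$, with $t>a$ and $\Theta(X)<1+\eps_0$, then $\liminf R(X_j)>0$. The tracks converge locally in the Hausdorff sense. Near regular points of $\cN$, the convergence is $C^2$ with multiplicity one.
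\item[(c)] If $X_j\in\cN_j$ converge to $X$, and $R(X_j)\to r>0$ with either $t-r^2>a$ or $a=-\infty$, then $X$ is regular, $R(X)=r$, and $H(X_j)\to H(X)$.
\end{enumerate}
In particular, if $a=-\infty$, then $\cN$ is $(\alpha,1.9,\rho)$-controlled.
\end{proposition}

\begin{proof}
\emph{Step 1: the weak limit.} By \eqref{C1} we have $|A|\leq|H|/\alpha+1/\rho_j$. So the error $f_j=F_j-H$ satisfies
\begin{equation}\label{eq_error}
|f_j|\leq C\delta_j(|H|+1).
\end{equation}
For a test function $\varphi\geq0$,
\begin{equation}\label{eq_brakke}
\frac{d}{dt}\int\varphi\,d\mu^j_t=-\int(H+f_j)(\varphi H+\partial_\nu\varphi)\,d\mu^j_t .
\end{equation}
By \eqref{C2}, the area in unit balls is uniformly bounded. Taking for $\varphi$ the square of a cutoff function, and absorbing by means of \eqref{eq_error}, we obtain a uniform bound for $\iint H^2$ over unit parabolic balls. Hence $\iint f_j^2\to0$ uniformly over such balls, and the terms in \eqref{eq_brakke} that contain $f_j$ tend to zero in $L^1(dt)$.

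The proof of the compactness theorem \cite[Sec.\ 7]{Ilmanen} now applies. The functions $t\mapsto\int\varphi\,d\mu^j_t$ are uniformly semi-decreasing, so along a subsequence the measures converge at every time. At almost every time, a further subsequence has locally bounded $\int H^2$ and converges as integral varifolds. Lower semicontinuity then yields Brakke's inequality.

\emph{Step 2: almost monotonicity.} Let $\Phi$ be the backward heat kernel centered at $X_j=(x_j,t_j)$, and put $\xi=\langle x-x_j,\nu\rangle/(2(t_j-t))$. Huisken's computation gives
\begin{equation}
\frac{d}{dt}\int\Phi\,d\mu^j_t=-\int\Phi\,(H-\xi)(H-\xi+f_j)\,d\mu^j_t\leq\frac14\int\Phi f_j^2\,d\mu^j_t .
\end{equation}
Integrate this from the time $t-r'^2$ in (a) to $t_j-r_j^2$. On this interval $\Phi$ is uniformly bounded and has Gaussian decay, so the right hand side contributes $o(1)$ by Step 1. This proves (a).

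\emph{Step 3: local regularity.} Let $X_j\to X$ be as in (b), and suppose that $R(X_j)\to0$. Choose $s_0>0$ with $\Theta(X,2s_0)<1+\eps_0$. Let $s_j$ be the largest $s\leq s_0$ with $\Theta_j(X_j,s)\geq1+\eps_0$, and put $s_j=0$ if there is no such $s$. By (a), $s_j\to0$.

Rescale $\cN_j$ around $X_j$ by the inverse of $r_j=\max\{s_j,R(X_j)\}$, and restrict to times at most $0$. Steps 1 and 2 apply to the rescaled flows. Their limit $\cN'$ is ancient, has finite entropy, and satisfies $\Theta(0,s)\leq1+\eps_0$ for all $s>1$. By \eqref{eq_gap}, its entropy is at most one.

If $r_j=s_j$ for infinitely many $j$, this contradicts (a), because the rescaled flows have $\Theta_j(0,1)\geq1+\eps_0$. Otherwise, the rescaled flows have $R(0)=1$, and so $|H(0)|\geq\alpha$ by \eqref{C1}. By Lemma \ref{lemma_interior}, $\cN'$ then contains a smooth piece on which $H\neq0$. But a flow of entropy at most one is selfsimilar around each of its points, and so it is flat near each smooth point. This contradiction proves the first assertion of (b).

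Wherever $R(X_j)$ is bounded below, the sheets of $\cN_j$ converge in $C^2$ by Lemma \ref{lemma_interior}. The density of the limit is then a positive integer, which equals one by \eqref{C2}. Applying this to points with $\Theta(X)=0$ shows that the tracks converge. If $\Theta(X)=1$, then $\Theta<1+\eps_0$ in a neighborhood of $X$, and we obtain $C^2$-convergence with multiplicity one there. In particular, $\cN$ is unit-regular.

\emph{Step 4: the regularity scale.} In the situation of (c), the preceding paragraph shows that $\cN$ is regular in $P(X,r)$, with $|A|\leq1/r$, and that $H(X_j)\to H(X)$. Suppose that $R(X)>r'>r$, with $r'$ close to $r$. Then (b) gives $C^2$-convergence near the closure of $P(X,r')$, where $|A|<1/r'$. So $R(X_j)\geq r'$ for large $j$, which is false. This proves (c). The last assertion follows from (b), (c) and the lower semicontinuity of Gaussian areas.
\end{proof}

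\subsection{Ancient limits}

The next theorem is the source of the improvement of constants.

\begin{theorem}[ancient limits]\label{thm_ancient}
If $a=-\infty$ and $\rho=\infty$, then $\cN$ is empty or is the restriction of a model.
\end{theorem}

\begin{proof}
Let $\mathcal S$ be a blowdown of $\cN$. By a diagonal argument, $\mathcal S$ is itself a limit of rescalings of the $\cN_j$ that satisfy \eqref{eq_setting} with $\rho=\infty$. Hence it is $(\alpha,1.9,\infty)$-controlled. We may assume that it is not empty.

The time $-1$ slice $\Sigma$ is an integral varifold that satisfies the shrinker equation. It has multiplicity one almost everywhere by \eqref{C2}. By Allard's theorem, its regular points are dense in its support. At a regular point we have $|H|\leq|x|/2$, and thus $R\geq2\alpha/|x|$ by \eqref{C1}. This lower bound is locally uniform. Hence every point of $\Sigma$ is regular.

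If $H$ vanishes at some point of $\Sigma$, then $R=\infty$ at that point, and so $A\equiv0$. If $H$ vanishes nowhere, then each component of $\Sigma$ is a cylinder by \cite[Thm.\ 0.17]{CM_generic}. In both cases, \eqref{C2} allows only one component. If $\Sigma$ is a hyperplane, then $\cN$ has entropy one and is a static hyperplane. If $\Sigma$ is a cylinder, then Theorem \ref{thm_BL}(a) applies.
\end{proof}

\section{Approximation by controlled graphs}\label{sec_graphs}

We now fix $M$ as in Theorem \ref{thm_main} and write points of $\R^{n+2}$ as $(x,z)$. The goal of this section is Theorem \ref{thm_control}.

\subsection{Setting up the approximation}

Let $M'$ range over a small neighborhood of $M$. Choose $\sigma\in(0,1)$ such that $d_{M'}$ is smooth in the $4\sigma$-neighborhood of every such $M'$. An admissible speed is at least $H/2$ on round spheres. So we can fix $T$ such that a ball containing all these neighborhoods disappears before time $T-1$ under every admissible flow. From now on, constants may depend on $M$, but not on the parameters $c,L,\eps$ introduced below.

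\emph{The speed.} Let $F=\tr A+E$ be $\delta$-admissible, and let $\eps\in(0,1)$. Fix an even cutoff function $\chi$ which equals one on $[-\frac18,\frac18]$ and is supported in $(-\frac14,\frac14)$. For a unit vector $\hat\nu=(\nu',\nu_z)$ with $|\nu_z|<\frac14$, put $\nu=\nu'/|\nu'|$. Let $Q$ be the orthogonal projection onto $\nu^\perp\cap\R^{n+1}$, and let $\tau$ be a unit vector orthogonal to $\hat\nu$ and to the image of $Q$. Define
\begin{equation}\label{eq_lift}
\hat F(\hat A,\hat\nu)=\tr\hat A+\chi(\nu_z)\,\chi\Big(\frac{|\hat A\tau|}{|\hat A|}\Big)\Big(1-\chi\Big(\frac{|\hat A|}{\eps}\Big)\Big)E(Q\hat AQ,\nu).
\end{equation}
Where the cutoff functions do not vanish, we have $|Q\hat AQ|\geq\frac12|\hat A|>0$. Hence $\hat F$ is a smooth $C_n\delta$-admissible speed in $\R^{n+2}$. It depends affinely on $E$.

\emph{The initial graph.} Fix a smooth function $\beta:(-\infty,0)\to(0,\sigma)$ with $\beta'>0$ and $\beta(z)=\frac\sigma2e^z$ for $z\leq-1$. We require that $\beta^{-1}$, extended by zero to $[\sigma,\infty)$, is smooth. Given $c\in(0,\sigma)$ and $L\geq2$, put $\eps=c/L$ and
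\begin{equation}
S(z)=\eps z+\beta(z-L)-\beta(-z-L)\qquad(|z|<L).
\end{equation}
Extend $S^{-1}$ by the constants $\pm L$, and let $U_0=S^{-1}\circ d_{M'}$. The graph of $U_0$ is an almost vertical wall over $M'$, which joins a floor at height $-L$ to a plateau at height $L$. These graphs have uniformly bounded geometry and uniform tubular neighborhoods. We orient them by the outward normal of the epigraph, and we put
\begin{equation}
\zeta=-\nu_z>0,\qquad g(z)=\eps+e^{z-L}+e^{-z-L}.
\end{equation}
On the wall we have $\zeta=S'/\sqrt{1+S'^2}$. Thus
\begin{equation}\label{eq_initial}
C^{-1}g\leq\zeta\leq Cg\qquad\text{at time }0 .
\end{equation}

\emph{The flow.} Let $\cN^\eps$ be the evolution of this graph with speed $\hat F$. It is the graph of a function $U$, which solves a smooth parabolic equation $U_t=\hat F/\zeta$ whose right hand side depends only on $DU$ and $D^2U$. We consider the maximal solution having bounded derivatives on compact time intervals. Put $u^\eps=\eps U$. The maximum principle for $U$, $DU$ and $U_t$ gives
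\begin{equation}\label{eq_lip}
|u^\eps|\leq c,\qquad|Du^\eps|\leq1,\qquad|u^\eps_t|\leq C .
\end{equation}
By Lemma \ref{lemma_interior} and Schauder theory, the solution can be continued as long as its curvature stays bounded.

There is a uniform time $t_0\in(0,T)$ such that
\begin{equation}\label{eq_layer}
\begin{gathered}
\text{on $[0,t_0]$, the flow is a normal graph over its initial slice,}\\
\text{with small $C^2$-norm and uniformly bounded $C^{2,1/2}$-norm.}
\end{gathered}
\end{equation}
Indeed, the normal graph function vanishes at time zero. As long as its $C^2$-norm is small, the estimate in the proof of Lemma \ref{lemma_interior} holds up to time zero, and it bounds the $C^2$-norm by $Ct^{1/4}$.

\begin{lemma}[slope estimate]\label{lemma_slope}
There is a $\kappa_0>0$ such that $\zeta\geq\kappa_0\,g(z)$ on $\cN^\eps$, as long as the flow exists and $t\leq T$.
\end{lemma}

\begin{proof}
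We have $|g'|\leq g$ and $0\leq g''\leq g$. By \eqref{eq_Dz},
\begin{equation}\label{eq_Dg}
\cD g=g'\,\cD z-g''a(\nabla z,\nabla z)\leq C\delta|A|\,g,\qquad|\cD g|\leq C(1+|A|)\,g .
\end{equation}
Hence $\cJ g\leq(C\delta|A|-\frac12|A|^2)g\leq g$. So $e^{-t}g$ is a subsolution, while $\cJ\zeta=0$. The assertion follows from \eqref{eq_initial} and the maximum principle.
\end{proof}

\subsection{The limiting mean curvature flows}

Let $M'\to M$, $c\to0$ and $L\to\infty$, and translate the initial graphs. If the plateau or the floor is moved to height zero, then they converge to a horizontal translate of one of two complete graphs $S^\pm$, or to the hyperplane $\{z=0\}$. Apart from their horizontal parts, $S^\pm$ are given by $d_M=\pm\beta(\pm z)$. If instead both the plateau and the floor move off to infinity, then the limit is a translate of $M\times\R$ or is empty.

Accordingly, let $\mathcal E$ be the class of unit-regular integral Brakke flows on intervals $[0,t_*)$, with $t_0\leq t_*\leq T$, that satisfy \eqref{eq_layer} and one of the following two conditions.
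\begin{enumerate}
\item[(V)] The initial slice is a translate of $M\times\R$, or it is empty.
\item[(G)] The initial slice is a horizontal translate of $S^\pm$, or it is $\{z=0\}$. The flow is smooth, its slices meet each vertical line at most once, and $|\nu_z|\geq\kappa_0e^{-|z|}$.
\end{enumerate}
The initial slices have uniformly bounded entropy, and hence so do these flows.

\begin{lemma}[vertical flows]\label{lemma_vertical}
Every tangent flow of a flow $\cN\in\mathcal E$ of type (V), taken at a point of its track, is a hyperplane or a cylinder of multiplicity one.
\end{lemma}

\begin{proof}
We may assume that the initial slice is $M\times\R$. Let $\bar\mu_t$ be the product with $\R$ of the Brakke flow of $M$, and let $\mu_t$ be the measures of $\cN$. The track of $\cN$ lies in the level set flow of $M\times\R$ by \cite[Sec.\ 10]{Ilmanen}. This level set flow is $\cM(M,H)\times\R$, the track of $\bar\mu_t$. The singular set of $\cM(M,H)$ has parabolic dimension at most $n-1$ by \cite{White_strat}. So $\bar\mu_t$ is the Hausdorff measure on the time $t$ slice of its track.

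By compactness and upper semicontinuity, there is an $r<\sqrt{t_0}$ such that the Gaussian ratios $\bar\Theta$ of $\bar\mu_t$ satisfy $\bar\Theta(X,r)\leq1.6$ whenever $t\geq t_0$. Suppose that $\mu_t\leq\bar\mu_t$ for almost every $t\leq s$. By \eqref{eq_layer}, this holds for $s=t_0$. The monotonicity formula, applied at a suitable scale between $r/2$ and $r$, shows that $\cN$ has density at most $1.6$ up to time $s+r^2/4$. So $\mu_t$ has multiplicity one, and therefore $\mu_t\leq\bar\mu_t$, for almost every $t\leq s+r^2/4$.

By induction, $\mu_t\leq\bar\mu_t$ for almost every $t$. Each tangent flow of $\cN$ is thus dominated by a hyperplane or a cylinder of multiplicity one. By the constancy theorem, it is equal to it.
\end{proof}

\begin{proposition}[control of the limiting flows]\label{prop_euclid}
There is a $\rho>0$ such that every flow in $\mathcal E$ is $(3\alpha,1.7,3\rho)$-controlled.
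\end{proposition}

\begin{proof}
Otherwise, there are flows $\cN_k\in\mathcal E$, points $X_k=(y_k,t_k)$ and scales $r_k\to0$, such that one of two things happens. Either $X_k$ is regular with $R(X_k)=r_k$ and $r_k|H(X_k)|<3\alpha$, or $G_{y_k,r_k}(\mu^k_{t_k})>1.7$. By \eqref{eq_layer}, we have $t_k\geq t_0$ for large $k$. Translate in space so that $y_k=0$, and pass to a limit $\cN$, with $X_k\to X$.

Suppose first that the $\cN_k$ are of type (G), and that the heights of the points $y_k$ were bounded before the translation. Then near $X$ the $\cN_k$ are graphs of uniformly bounded slope. By the interior estimates of Ecker--Huisken \cite{EH}, they converge smoothly with multiplicity one, so $\Theta(X)\leq1$. In all other cases $\cN$ is of type (V). Hence, by Lemma \ref{lemma_vertical}, either $\Theta(X)\leq1$ or the tangent flow at $X$ is a multiplicity one cylinder.

In particular, $\Theta(X)<1.6$. By the monotonicity formula, $G_{0,r_k}(\mu^k_{t_k})\leq1.6$ for large $k$. So the first alternative holds. If $\Theta(X)\leq1$, then the local regularity theorem bounds $R(X_k)$ from below, which is impossible. If the tangent flow is a cylinder, then for a small fixed $r$ and all large $k$, the slice of $\cN_k$ at time $t-r^2$ is as close as we wish to a cylinder at scale $r$. Theorem \ref{thm_BL}(c) and Lemma \ref{lemma_alpha} then give $R(X_k)|H(X_k)|\geq3\alpha$, a contradiction.
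\end{proof}

We fix $\rho$ so small that, in addition, $16\rho^2<t_0$ and all the flows $\cN^\eps$ are $(3\alpha,1.7,3\rho)$-controlled on $[0,t_0]$. This is possible by \eqref{eq_layer}.

\subsection{Control at all scales}

\begin{theorem}[uniform control]\label{thm_control}
There are $\delta_1,c_1>0$, $L_1<\infty$ and a neighborhood $\cU$ of $M$ with the following property. If $F$ is $\delta_1$-admissible, $M'\in\cU$, $c\leq c_1$ and $L\geq L_1$, then $\cN^\eps$ exists on $[0,T]$ and is $(\alpha,1.9,\rho)$-controlled.
\end{theorem}

\begin{proof}
Let $t_*\in[t_0,T]$ be the supremum of the times up to which $\cN^\eps$ exists and is $(\alpha,1.9,\rho)$-controlled. Before time $t_*$ we have $|A|\leq|H|/\alpha+1/\rho$ and $|\hat F-H|\leq C\delta|A|$. So, for small $\delta$,
\begin{equation}\label{eq_pinch}
|A|\leq C(1+|\hat F|).
\end{equation}
Since $|\hat F|\leq|U_t|\leq C/\eps$, the flow continues beyond $t_*$ with bounded derivatives, and it is controlled on the closed interval $[0,t_*]$.

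Suppose that it is even $(2\alpha,1.8,2\rho)$-controlled on $[0,t_*]$. Then it remains $(\alpha,1.9,\rho)$-controlled for a short additional time. Indeed, for fixed $\eps$, the conditions \eqref{C1} and \eqref{C2} hold automatically below some positive scale, and above that scale they persist by uniform continuity. So $t_*=T$ in this case.

Therefore, if the theorem fails, then there are flows $\cN_j$ with $\delta_j\to0$, $M_j\to M$, $c_j\to0$ and $L_j\to\infty$, which are $(\alpha,1.9,\rho)$-controlled on $[0,t_j]$, and there are points $X_j=(y_j,t_j)$ and scales $r_j\leq2\rho$ such that either
\begin{equation}\label{eq_V1}
X_j\in\cN_j,\qquad R(X_j)=r_j,\qquad r_j|H(X_j)|<2\alpha,
\end{equation}
or
\begin{equation}\label{eq_V2}
G_{y_j,r_j}(\mu^j_{t_j})>1.8 .
\end{equation}
By the choice of $\rho$, we have $t_j\geq t_0$. We restrict $\cN_j$ to $[0,t_j]$ and pass to subsequences freely.

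\emph{Case 1: $r_j\to0$.} Rescale around $X_j$ by $1/r_j$. By Theorem \ref{thm_ancient}, the limit is empty or is the restriction of a model. By Lemma \ref{lemma_alpha}, it is $(4\alpha,1.6,\infty)$-controlled. Now \eqref{eq_V1} contradicts Proposition \ref{prop_compact}(c), and \eqref{eq_V2} contradicts Proposition \ref{prop_compact}(a).

\emph{Case 2: $r_j\to r>0$.} Write $y_j=(x_j,z_j)$ and translate horizontally by $-x_j$. If $|z_j|-L_j$ stays bounded, translate the nearby plateau or floor to height zero. Otherwise, translate vertically by $-z_j$. Let $\cN$ be the limit provided by Proposition \ref{prop_compact}. It inherits \eqref{eq_layer}. We claim that $\cN\in\mathcal E$.

With the second normalization, $\cN$ is of type (V). With the first, Lemma \ref{lemma_slope} gives $|\nu_z|\geq\kappa_0e^{-|z|}$ at all regular points of $\cN$. By a diagonal argument and Theorem \ref{thm_ancient}, each tangent flow of $\cN$ is a selfsimilar model, that is, a hyperplane or a cylinder of multiplicity one. A cylinder has points with $\nu_z=0$, so it cannot occur. Hence $\cN$ is smooth. Its slices are transverse to the vertical lines and are $C^2$-limits of graphs, so they meet each vertical line at most once. Thus $\cN$ is of type (G), which proves the claim.

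By Proposition \ref{prop_euclid}, $\cN$ is $(3\alpha,1.7,3\rho)$-controlled. Since $r\leq2\rho$, Proposition \ref{prop_compact}(c) rules out \eqref{eq_V1}, and Proposition \ref{prop_compact}(a) rules out \eqref{eq_V2}. This proves the theorem.
\end{proof}

\section{The spacing of the level sets}\label{sec_spacing}

From now on, $F$ is $\delta_1$-admissible, $M'\in\cU$ and $c=c_1$. The only remaining parameter is $\eps=c/L$, which will tend to zero.

\subsection{Jacobi field estimates}

\begin{theorem}[Jacobi field estimates]\label{thm_jacobi}
On $\cN^\eps$, for $0\leq t\leq T$,
\begin{equation}\label{eq_twosided}
C^{-1}g(z)\,(1+|\hat F|)\leq\zeta\leq Cg(z)\,(1+|\hat F|).
\end{equation}
Moreover, if $v$ is bounded, vanishes at time zero and satisfies $|\cJ v|\leq\vartheta|A|$, then $|v|\leq C\vartheta(1+|\hat F|)$.
\end{theorem}

\begin{proof}
There are constants $K_1\geq1$ and $C_1$ such that
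\begin{equation}\label{eq_high}
C_1^{-1}|\hat F|\leq|A|\leq C_1|\hat F|,\qquad|\nabla\hat F|\leq C_1\hat F^2\qquad\text{wherever }|\hat F|\geq K_1 .
\end{equation}
The first part follows from \eqref{eq_pinch}. For the second, note that for large $K_1$ such points have $t>t_0$ and $R\geq\alpha/(2|\hat F|)$. So we can apply Lemma \ref{lemma_interior} at this scale.

Given $K\geq K_1$, choose smooth positive even functions $\psi_\pm$ which are constant on $[-K,K]$ and satisfy
\begin{equation}
\psi_\pm(s)=|s|\mp K\qquad\text{for }|s|\geq2K .
\end{equation}
We write $\psi$ for either of the functions $\psi_\pm(\hat F)$. Since $\cJ\hat F=0$, we have
\begin{align}
\cJ\psi&=q\,(\hat F\psi'-\psi)-\psi''a(\nabla\hat F,\nabla\hat F),\\
\cJ(g\psi)&=g\,\cJ\psi+\psi\,\cD g-2a(\nabla g,\nabla\psi).\label{eq_product}
\end{align}

Consider the region $|\hat F|\geq2K$. There
\[
\pm\cJ\psi_\pm=Kq\geq\frac{K\hat F^2}{2C_1^2}.
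\]
By \eqref{eq_Dg} and \eqref{eq_high}, the last two terms in \eqref{eq_product} are bounded by $C_2g\hat F^2$, where $C_2$ does not depend on $K$. We fix $K$ so large that $K/(2C_1^2)\geq C_2+1$.

In the region $|\hat F|\leq2K$, every term in \eqref{eq_product} is bounded by $Cg$. Indeed, $|A|$ is bounded there by \eqref{eq_pinch}, and $\nabla\hat F$ enters only where $|\hat F|\geq K$, so that \eqref{eq_high} applies. Altogether,
\begin{equation}\label{eq_barrier}
\pm\cJ(g\psi_\pm)\geq g\,(\hat F^2-C).
\end{equation}
Hence, for large $B$, the function $e^{Bt}g\psi_+$ is a supersolution and $e^{-Bt}g\psi_-$ is a subsolution. Both are comparable to $g\,(1+|\hat F|)$. At time zero they are comparable to $\zeta$, by \eqref{eq_initial}. For fixed $\eps$, all functions and coefficients are bounded, so the maximum principle applies and gives \eqref{eq_twosided}.

The inequality \eqref{eq_barrier} also holds with $g$ replaced by $1$. So, for large $B$, we have $\cJ(e^{Bt}\psi_+)\geq1+|\hat F|$. By \eqref{eq_pinch}, the functions $C\vartheta e^{Bt}\psi_+\pm v$ are supersolutions. They are positive at time zero, and the second assertion follows.
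\end{proof}

\subsection{Passing to the level set flow}

Let $u$ be the viscosity solution of \eqref{eq_levelset} with initial value $\max\{-c,\min\{d_{M'},c\}\}$, and let $\cM'=\{u=0\}$. By the choice of $T$, the set $\{u<c\}$ is bounded and lies in $\{t<T-1\}$.

\begin{lemma}[convergence]\label{lemma_visc}
As $\eps\to0$, we have $u^\eps\to u$ locally uniformly on $\R^{n+1}\times[0,T]$.
\end{lemma}

\begin{proof}
The initial values converge uniformly. By \eqref{eq_lip}, subsequences converge to bounded Lipschitz functions. The equation for $u^\eps$ is $u^\eps_t=\mathbf G_\eps(Du^\eps,D^2u^\eps)$, where
\begin{equation}
\mathbf G_\eps(p,Y)=W\hat F\Big(\frac{\hat P(Y\oplus0)\hat P}{W},\hat\nu\Big),\qquad W=\sqrt{\eps^2+|p|^2},\quad\hat\nu=\frac{(p,-\eps)}{W},
\end{equation}
and $\hat P=I-\hat\nu\otimes\hat\nu$. These operators are degenerate elliptic and satisfy $|\mathbf G_\eps|\leq C|Y|$.

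On compact subsets of $\{p\neq0\}$, we have $\nu_z\to0$ and $|\hat A\tau|\to0$ uniformly. So the cutoff functions in \eqref{eq_lift} equal one, except where $|\hat A|=o(1)$. Thus $\mathbf G_\eps$ converges there uniformly to the right hand side of \eqref{eq_levelset}. The bound $|\mathbf G_\eps|\leq C|Y|$ handles test functions with vanishing gradient and Hessian. Hence every limit is a viscosity solution, and it equals $u$ by uniqueness.
\end{proof}

\begin{proposition}[nondegeneracy]\label{prop_nondeg}
For small $\eps$, and with $W=(\eps^2+|Du^\eps|^2)^{1/2}$,
\begin{equation}\label{eq_nondeg}
W+|u^\eps_t|\geq C^{-1}\qquad\text{on }\{|u^\eps|\leq c/2\}.
\end{equation}
Moreover, the Euclidean distance in space-time satisfies
\begin{equation}\label{eq_dist}
\dist(X,\{u=s\})\leq C|u(X)-s|\qquad\text{whenever }|u(X)|,|s|\leq c/4 .
\end{equation}
Finally, if $z_\eps=o(1/\eps)$, then the tracks of the vertical translates $\cN^\eps-(0,z_\eps)$ converge locally in the Hausdorff sense to $\cM'\times\R$.
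\end{proposition}

\begin{proof}
On $\{|u^\eps|\leq c/2\}$ we have $|z|\leq L/2$, and so $g\leq2\eps$ for small $\eps$. Since $\zeta=\eps/W$ and $\hat F=u^\eps_t/W$, the upper bound in \eqref{eq_twosided} gives \eqref{eq_nondeg}.

For $t\leq t_0$ the speed is bounded, so \eqref{eq_nondeg} bounds $|Du^\eps|$ from below there. Let $\chi_0:[0,T]\to[0,1]$ be smooth, with $\chi_0(0)=0$ and $\chi_0=1$ on $[t_0,T]$. The vector field $(Du^\eps,\chi_0u^\eps_t)$ is bounded and is tangent to $\{t=0\}$. On $\{|u^\eps|\leq c/2\}$, the derivative of $u^\eps$ along it is at least $C^{-1}$.

Let $X$ and $s$ be as in \eqref{eq_dist}. Following this vector field from $X$, forwards or backwards, we reach $\{u^\eps=s\}$ after a length of at most $C|u^\eps(X)-s|$. The path stays in a fixed compact set. By Lemma \ref{lemma_visc}, it cannot reach time $T-1$ when $\eps$ is small. Letting $\eps\to0$ proves \eqref{eq_dist}.

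The translated track is $\{(x,z,t):u^\eps(x,t)=\eps(z+z_\eps)\}$. Its limit points lie in $\cM'\times\R$. Conversely, every point of $\cM'\times\R$ is such a limit, by the paths just constructed.
\end{proof}

\section{Proofs of the main results}\label{sec_conclusion}

\subsection{Blowup limits}

\begin{proposition}[blowup limits]\label{prop_blowup}
Let $\cM_j=\cM(M_j,F_j)$, where $M_j\in\cU$ and $F_j$ is $\delta_j$-admissible with $\delta_j\to0$. Let $X_j\in\cM_j$ have $t_j\geq t_0$, and let $r_j\to0$. Then a subsequence of the flows $\cM_j$, rescaled by $1/r_j$ around $X_j$, converges locally in the Hausdorff sense to a model $\cZ$. Near each regular point of $\cZ$, the rescaled flows are regular for large $j$ and converge in $C^2$.
\end{proposition}

\begin{proof}
All flows in this proof are rescaled by $1/r_j$, around $X_j$ or around $(x_j,0,t_j)$. After passing to a subsequence, $\cM_j$ converges to a closed set $\cZ$ that contains the origin. By Proposition \ref{prop_nondeg}, we can choose $\bar\eps_j>0$ so small that the tracks of $\cN^{\eps_j}_j$ converge to $\cZ\times\R$ for every choice of $\eps_j\leq\bar\eps_j$. By Theorem \ref{thm_control}, these flows satisfy \eqref{eq_setting}, with $a=-\infty$ and $b=\rho=\infty$. By Theorem \ref{thm_ancient}, $\cZ\times\R$ is a model in $\R^{n+2}$. Hence $\cZ$ is a model in $\R^{n+1}$.

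Let $Y$ be a regular point of $\cZ$. Proposition \ref{prop_compact}(b) applies for every choice of $\eps_j\leq\bar\eps_j$. So there is a fixed neighborhood of $Y\times\{0\}$ in which, for all large $j$ and all $\eps\leq\bar\eps_j$, the flow $\cN^\eps_j$ is a single sheet with uniformly bounded curvature. Now let $\eps\to0$ with $j$ fixed. By Lemma \ref{lemma_interior}, $\cM_j$ is near $Y$ a single graph with uniform $C^{2,1/2}$-bounds, and it solves \eqref{eq_flow} classically. The assertion follows.
\end{proof}

\subsection{Proof of the structural stability theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We decrease $\delta\leq\delta_1$ finitely many times in the course of the proof.

(i) By \eqref{eq_dist}, every point of $\cM'$ is a limit of points with $u>0$, and also of points with $u<0$.

(ii) For $t<t_0$, let $\eps\to0$ in \eqref{eq_layer}, using Proposition \ref{prop_nondeg}. For $t\geq t_0$, a sequence of counterexamples with $\delta\to0$ and $r\to0$ would contradict Proposition \ref{prop_blowup}.

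(iii) We first show that, for small $\delta$, a point $X\in\cM'$ is regular as soon as $\cM'$ is a single sheet of bounded curvature in some backward ball $P(X,r)$. Otherwise, take counterexamples with $\delta_j\to0$. Choose $r_j$ so small that the rescaled flows converge, for negative times, to a static hyperplane. The model in Proposition \ref{prop_blowup} is then this hyperplane. So $X_j$ is regular for large $j$, a contradiction.

Now let $X$ be singular. We claim that $X$ has a neighborhood $B\times I$ such that, for all small $\eps$, we have $|\hat F|\geq1$ on the part of $\cN^\eps$ lying over $B\times I$. If not, there are $Y_k\to X$ and $\eps_k\to0$ such that $|\hat F|<1$ at the point of $\cN^{\eps_k}$ over $Y_k$. By \eqref{eq_pinch} and \eqref{C1}, the regularity scale at these points is bounded below. Their heights are $u^{\eps_k}(Y_k)/\eps_k=o(1/\eps_k)$. By Proposition \ref{prop_nondeg} and Lemma \ref{lemma_interior}, $\cM'$ has bounded curvature in a backward ball around $X$. By \eqref{C2}, it is a single sheet in a smaller such ball. Hence $X$ is regular, and this contradiction proves the claim.

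On $B\times I$ we therefore have $|u^\eps_t|\geq W$. After shrinking the neighborhood, \eqref{eq_nondeg} gives $|u^\eps_t|\geq C^{-1}$ there. In particular, $u^\eps_t$ has a constant sign on $B\times I$. Letting $\eps\to0$ along a subsequence, we obtain, for one choice of sign,
\begin{equation}
\pm\big(u(x,t_2)-u(x,t_1)\big)\geq C^{-1}(t_2-t_1)\qquad(x\in B,\ t_1<t_2\text{ in }I).
\end{equation}
This implies (iii).

(iv) Let $\kappa\in(0,1)$. We claim that the following holds if $\delta$ and $r$ are small, depending on $\kappa$. For every singular point $X=(x,t)$, there is an affine subspace $V\subset\R^{n+1}$ of dimension $n-1$ such that all singular points within parabolic distance $r$ of $X$ lie within parabolic distance $\kappa r$ of $V\times\{t\}$. Indeed, in Proposition \ref{prop_blowup}, limits of singular points are singular points of $\cZ$. The singular set of a model lies in such a subspace within one time slice. So the claim follows by contradiction.

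Consequently, the singular set in a parabolic ball of radius $r$ around a singular point is covered by $C_n\kappa^{1-n}$ parabolic balls of radius $4\kappa r$ around singular points. Choose $\kappa$ such that
\[
C_n\kappa^{1-n}(4\kappa)^{n-1+\eta}\leq\tfrac12 .
\]
Iterating the covering shows that the singular set has vanishing $(n-1+\eta)$-dimensional parabolic Hausdorff measure.

(v) The speeds $F_\theta=(1-\theta)F+\theta F'$, $0\leq\theta\leq1$, are $\delta$-admissible. The corresponding graph functions $U_\theta$, all with initial surface $M'$, depend smoothly on $\theta$. The normal variation $v=\zeta\,\partial_\theta U_\theta$ vanishes at time zero and satisfies $\cJ v=\hat F'-\hat F$. Hence $|\cJ v|\leq\vartheta|A|$. By both parts of Theorem \ref{thm_jacobi}, and since $g\geq\eps$,
\begin{equation}
|\partial_\theta u^\eps_\theta|=\frac{\eps|v|}{\zeta}\leq\frac{C\vartheta\,\eps}{g}\leq C\vartheta .
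\end{equation}
So replacing $F$ by $F'$ changes the level set function by at most $C\vartheta$. By the comparison principle, replacing $M'$ by $M''$ changes it by at most $\sup|d_{M'}-d_{M''}|$.

If the total change is at most $c/4$, then (v) follows from \eqref{eq_dist}, applied to both flows with $s=0$. Otherwise (v) is trivial, since both flows lie in a fixed bounded set.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{thm_spheres}]
By \cite[Cor.\ 1.3]{BK}, the mean curvature flow of an embedded two-sphere has only cylindrical singularities. By \cite[Cor.\ 1.4]{BK}, the same holds for an open and dense set of closed surfaces. Let $\mathcal G$ be the union of this set with the open set of embedded two-spheres.

We may assume that $\eta<1$. Cover $\mathcal C$ by finitely many of the neighborhoods provided by Theorem \ref{thm_main}, and take the smallest of the constants $\delta$. By (iv), the set of singular times has Hausdorff dimension at most $(1+\eta)/2<1$. The other assertions are (i)--(iii), together with the list of models in $\R^3$.

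Finally, for $\gamma\equiv1$ on $S^n$ we have $D^2\gamma(\nu)=P$. So for \eqref{eq_aniso} the error $E=\tr\big((mD^2\gamma-P)A\big)$ is linear in $A$, with coefficients that are small in $C^3(S^n)$ when $\gamma$ and $m$ are close to $1$. Thus the speed is $\delta$-admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_meanconvex}]
By \cite{White_size,White_nature,White_subsequent}, see also \cite{HK}, the mean curvature flow of such a hypersurface has only cylindrical singularities. Hence Theorem \ref{thm_main} applies.
\end{proof}

\end{document}
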